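# Limit multiplicities for non-uniform lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a semisimple Lie group and let $(\Gamma_n)$ be a sequence of non-uniform irreducible arithmetic lattices that converges to the trivial group in the sense of Benjamini and Schramm. We show that
$$\lim_{n\to\infty}\frac{m(\pi,\Gamma_n)}{\operatorname{vol}(G/\Gamma_n)}=d(\pi)$$
for every irreducible unitary representation $\pi$, where $m$ is the multiplicity and $d$ the formal degree. The lattices need not be nested, commensurable or congruence. In a centre-free simple group of rank at least two, the formula thus holds for every sequence of pairwise non-conjugate non-uniform lattices.

The main tool is an $L^s$-bound, with $s>1$ and uniform in the lattice, for a weighted count of short elements. We obtain it by dilating these elements along the nilpotent cone.

We further show that the cuspidal spectrum of principal congruence subgroups converges to the Plancherel measure for every isotropic, almost simple, simply connected group over $\mathbb Q$. No hypothesis on intertwining operators is needed.

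## 1. Introduction

Let $G$ be a connected linear semisimple Lie group without compact factors and let $\Gamma<G$ be a lattice. Write $R$ for the representation on $L^2(G/\Gamma)$, and $m(\pi,\Gamma)$ for the multiplicity of $\pi\in\widehat G$ as a subrepresentation of $R$. Let $d(\pi)$ be the formal degree, with $d(\pi)=0$ if $\pi$ is not square integrable. In 1978 DeGeorge and Wallach [DW1] proved the *limit formula*
$$\lim_{n\to\infty}\frac{m(\pi,\Gamma_n)}{\operatorname{vol}(G/\Gamma_n)}=d(\pi)\tag{1.1}$$
for towers of cocompact lattices, that is, for decreasing sequences of finite index normal subgroups with trivial intersection. They conjectured [DW2] that the measures $\operatorname{vol}(G/\Gamma_n)^{-1}\sum_\pi m(\pi,\Gamma_n)\delta_\pi$ converge to the Plancherel measure. Delorme [De] proved this for such towers.

Abert, Bergeron, Biringer, Gelander, Nikolov, Raimbault and Samet [ABB+] showed that towers are inessential. Both statements hold for every *uniformly discrete* sequence of lattices that converges to the trivial group in the sense of Benjamini and Schramm. Uniform discreteness, however, forces the lattices to be cocompact.

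Much less is known for non-uniform lattices. Building on Rohlfs and Speh [RS], Savin [Sav] proved (1.1) for cuspidal multiplicities in towers of arithmetic groups. Convergence to the Plancherel measure for principal congruence subgroups was obtained by Deitmar and Hoffmann [DH] in rank one, and by Finis, Lapid and Müller [FLM] for $\mathrm{GL}_n$ and $\mathrm{SL}_n$. Finis and Lapid [FL1, FL2] treated general congruence subgroups for a list of groups that includes the inner forms of $\mathrm{SL}_n$ and the quasi-split classical groups. For other groups their method depends on two conjectural bounds for intertwining operators, called (TWN) and (BD). All these results stay within one commensurability class. Across commensurability classes there are results for $\mathrm{SL}_2$ [Rai, Mat] and for Betti numbers [ABBG].

To our knowledge, two problems have remained open. Does (1.1) hold for all convergent sequences of non-uniform lattices? Does the spectrum of principal congruence subgroups converge to the Plancherel measure for all groups? We settle the first for arithmetic lattices, and the second for the cuspidal spectrum.

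Let $\nu_\Gamma$ be the invariant probability measure on $G/\Gamma$ and let $\Gamma_x$ be the stabilizer of $x\in G/\Gamma$.

**Definition 1.1.** A lattice $\Gamma$ is *integral* if $\operatorname{Ad}\Gamma$ preserves a full $\mathbb Z$-lattice $\mathfrak g_{\mathbb Z}\subset\mathfrak g$ whose $\mathbb Q$-span $\mathfrak g_{\mathbb Q}$ is a Lie algebra. A sequence $(\Gamma_n)$ *converges to the trivial group* if for every compact $S\subset G$,
$$\nu_{\Gamma_n}\{x:(\Gamma_n)_x\cap S\not\subset\{e\}\}\to0 .$$

Every non-uniform irreducible arithmetic lattice is integral [WM, §5.3]. By Margulis' arithmeticity theorem [Mar], this covers all non-uniform irreducible lattices if $G$ has rank at least two.

**Theorem A.** *Let $\pi\in\widehat G$.*

1. *There is a constant $C_\pi$ such that $m(\pi,\Gamma)\le C_\pi\operatorname{vol}(G/\Gamma)$ for every integral lattice $\Gamma$.*
2. *The limit formula (1.1) holds for every sequence of integral lattices that converges to the trivial group.*

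If $G$ is centre-free, has property (T) and has rank at least two, then every sequence of pairwise non-conjugate irreducible lattices converges to the trivial group [ABB+, Theorem 1.5]. So (1.1) holds for *every* such sequence of non-uniform lattices. Other convergent sequences are given in [FHR].

The obstacle is that the stabilizers $\Gamma_x$ contain many elements near the identity. Fix a norm on $\mathfrak g$ and a small radius $\rho$ as in Section 2, and put
$$\Sigma_x=\{y\in\mathfrak g:\exp y\in\Gamma_x\},\qquad N(x)=\#\{y\in\Sigma_x:|y|\le\rho\}.$$
The kernel of $R(f)$ is bounded on the diagonal by a multiple of $N$, but $N$ is not integrable. We therefore add a weight. Let $\varepsilon(x)$ be the least $r\le\rho$ such that the nilradical of some proper parabolic subalgebra is spanned by elements of $\Sigma_x$ of norm at most $r$. If there is no such $r$, put $\varepsilon(x)=\rho$.

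**Theorem B.** *For every $\eta>0$ there are $s>1$ and $C$ such that every integral lattice $\Gamma<G$ satisfies*
$$\int_{G/\Gamma}\big(N(x)\,\varepsilon(x)^\eta\big)^s\,d\nu_\Gamma(x)\le C .$$

Our argument resembles an idea of Caspers, Janssens, Krishnaswamy-Usha and Miaskiwskyi [CJKM]. To pass from $G$ to a discrete subgroup without almost invariant neighbourhoods of the identity, they quantify the defect. They use sets that collapse onto the nilpotent cone, where invariant volume scales by an exact power under dilation. We quantify the failure of uniform discreteness by an analogous scaling, though we use none of their theorems.

For an integral lattice the short vectors of $\Sigma_x$ lie on the nilpotent cone, and we dilate all of them at once. Invariant volume then grows by an exact factor $e^{\kappa t}$. The covolume of the short vectors grows by at most $e^{(\kappa-1)t}$, unless they span a whole nilradical. In that case the weight $\varepsilon^\eta$ provides the gain.

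Expanding short elements by conjugation goes back to Kazhdan and Margulis [KM]. Gelander, Levit and Margulis [GLM] used it to prove a uniform tail bound, which controls a small moment of $N$. Abert and Biringer [AB] push volume out of the thin part in negative curvature. Our height function follows Eskin, Margulis and Mozes [EMM]. The new point in Theorem B is that the exponent exceeds one.

For the last result, let $\mathbf G\subset\mathrm{SL}_m$ be a simply connected, almost $\mathbb Q$-simple, $\mathbb Q$-isotropic group. Put $G=\mathbf G(\mathbb R)$ and let $\Gamma(n)$ be the principal congruence subgroup of level $n$. Write $R_{\rm cusp}$ for the restriction of $R$ to cusp forms.

**Theorem C.** *For every $f\in C_c^\infty(G)$,*
$$\lim_{n\to\infty}\frac{\operatorname{tr}R_{\rm cusp}(f)}{\operatorname{vol}(G/\Gamma(n))}=f(e).$$

By Sauvageot's density theorem [Sau], applied as in [FLM, §2], the normalized cuspidal multiplicity of a bounded Jordan measurable set of tempered representations therefore tends to its Plancherel measure. That of a bounded set of non-tempered representations tends to zero. Theorem C applies, for instance, to $E_8(\mathbb Z)$.

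The upper bound in Theorem C comes from Theorem B. For the lower bound we adapt an observation of Lindenstrauss and Venkatesh [LV]: the parameters of an Eisenstein series at $\infty$ and at a prime satisfy a relation. When the level grows, this relation involves an uncontrolled Dirichlet character. We show that the action of $\Gamma(1)/\Gamma(n)$ typically leaves only boundedly many possibilities for the value that matters.

We do not treat non-arithmetic lattices. We also do not bound the residual spectrum as a whole; Theorem A controls it one representation at a time.

*Structure of the paper.* Section 2 contains preliminaries. Sections 3 and 4 prove Theorems A and C, assuming Theorem B. Section 5 proves Theorem B and depends only on Section 2.

## 2. Preliminaries

### 2.1. Notation

Fix a Cartan involution $\theta$, with decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$ and maximal compact subgroup $K$. The Killing form and $\theta$ give an inner product on $\mathfrak g$, with closed balls $B_r$. Put $D=\dim\mathfrak g$. The regular representation of $G$ is denoted by $\lambda$.

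All lattices are integral. Constants never depend on $\Gamma$ or on $x\in G/\Gamma$. A vector is *rational at* $x=g\Gamma$ if it lies in $\operatorname{Ad}_g\mathfrak g_{\mathbb Q}$, and a subspace is rational if it is spanned by such vectors. A subalgebra is *unipotent* if it consists of nilpotent elements. Note that $\Sigma_{gx}=\operatorname{Ad}_g\Sigma_x$.

### 2.2. Parabolic subgroups and dilations

Parabolic subgroups $Q<G$ are always proper. We write $\mathfrak n_Q$ for the nilradical and $U_Q=\exp\mathfrak n_Q$.

Let $H_Q\in\mathfrak p$ be the grading element. For standard $Q$, a simple restricted root takes the value $1$ on $H_Q$ if it occurs in $\mathfrak n_Q$, and $0$ otherwise. In general $H_{kQk^{-1}}=\operatorname{Ad}_kH_Q$ for $k\in K$. The operator $\operatorname{ad}H_Q$ is symmetric, its eigenvalues are integers in $[-D,D]$, and $\mathfrak n_Q$ is the sum of its positive eigenspaces. Put
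$$\kappa_Q=\operatorname{tr}(\operatorname{ad}H_Q|_{\mathfrak n_Q})\in[1,D^2].$$

**Lemma 2.1.** *The map $\Phi_Q^t(g)=\exp(tH_{gQg^{-1}})\,g$ is a bijection of $G$. It commutes with right multiplication by $Q$ and multiplies Haar measure by $e^{\kappa_Qt}$.*

*Proof.* We have $G=KQ$ and $\Phi_Q^t(kq)=k\exp(tH_Q)q$. Haar measure is $dk\,d_rq$, where $d_rq$ is a right Haar measure on $Q$. Left translation by $\exp(tH_Q)$ multiplies $d_rq$ by $e^{\kappa_Qt}$. ∎

Borel and Tits [BT] attach to every nonzero unipotent subalgebra $\mathfrak u$ a parabolic subgroup $Q(\mathfrak u)$ with $\mathfrak u\subset\mathfrak n_{Q(\mathfrak u)}$. It is obtained by repeatedly passing to the unipotent radical of the normalizer. The assignment commutes with conjugation and preserves rationality.

### 2.3. Short elements

**Lemma 2.2.** *There are $\rho\in(0,1)$ and $M\in\mathbb N$, depending only on $G$, such that $\exp$ is injective on $B_\rho$ and the following hold.*

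1. *The vectors in $\Sigma_x\cap B_\rho$ are rational at $x$ and generate a unipotent subalgebra.*
2. *Let $\mathfrak u$ be a unipotent subalgebra that is rational at $x$. Then $\Gamma_x\cap\exp\mathfrak u$ is cocompact in $\exp\mathfrak u$. The additive group $L$ generated by $\Sigma_x\cap\mathfrak u$ is a lattice in $\mathfrak u$, and $ML\subset\Sigma_x$.*

*Proof.* (1) Let $y\in\Sigma_x$ be small. The characteristic polynomial of $\operatorname{Ad}\exp y$ has integer coefficients and is close to $(X-1)^D$, so the two are equal. Hence $\operatorname{ad}y$ is given by a finite logarithmic series, and $y$ is nilpotent and rational.

By the Zassenhaus theorem [Rag, Theorem 8.16], for small $\rho$ all the elements $\exp y$ lie in one connected nilpotent subgroup. By Lie's theorem the operators $\operatorname{Ad}\exp y$ are simultaneously triangular over $\mathbb C$. So the operators $\operatorname{ad}y$ are simultaneously strictly triangular.

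(2) The group $\operatorname{Ad}\Gamma$ has finite index in the stabilizer of $\mathfrak g_{\mathbb Z}$ in $\operatorname{Ad}G$, which gives cocompactness. The group $\Gamma_x\cap\exp\mathfrak u$ is a quotient of the free nilpotent group $\mathbb F$ of class $D$ on $D$ generators. The quotient map extends to the Malcev completions.

By Moore's theorem [Mo], a lattice in a simply connected nilpotent group lies between two lattices whose logarithms are additive groups. So there is $M$ with $M\operatorname{span}_{\mathbb Z}(\log\mathbb F)\subset\log\mathbb F$. Applying the quotient map gives $ML\subset\Sigma_x$. In particular $L$ is discrete. ∎

Let $\varepsilon_Q(x)\in(0,\infty]$ be the least $r$ such that $\mathfrak n_Q\cap\Sigma_x\cap B_r$ spans $\mathfrak n_Q$. Then $\varepsilon(x)=\min(\rho,\min_Q\varepsilon_Q(x))$. If $\varepsilon_Q(x)\le\rho$, then $Q$ is rational at $x$.

### 2.4. Kernels

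For $f\in C_c(G)$ and $x\in G/\Gamma$, define $f_x\in L^2(G/\Gamma)$ by $f_x(gx)=\sum_{\gamma\in\Gamma_x}f(g\gamma)$. With $f^*(g)=\overline{f(g^{-1})}$ we have
$$\langle\phi,f_x\rangle=(R(f^*)\phi)(x),\qquad R(h)f_x=(h*f)_x.\tag{2.1}$$
If $f$ is supported in a compact set $S$, then unfolding and covering $S^{-1}S$ by small sets give
$$\|f_x\|^2\le\#(\Gamma_x\cap S^{-1}S)\,\|f\|_2^2\le C_S\,N(x)\|f\|_2^2.\tag{2.2}$$
The map $f\mapsto f_x$ is isometric on such functions if $\Gamma_x\cap S^{-1}S=\{e\}$.

For a $G$-invariant orthogonal projection $E$, summing (2.1) over an orthonormal basis of its range gives
$$\int_{G/\Gamma}\|Ef_x\|^2\,dx=\|R(f)E\|_{\rm HS}^2.\tag{2.3}$$

### 2.5. Infinitesimal characters

Let $\mathcal X$ be the space of characters of the centre $Z(\mathfrak g)$ of the enveloping algebra. The map $\widehat G\to\mathcal X$ is continuous. By the Dauns–Hofmann theorem, every $z\in C_b(\mathcal X)$ is therefore a central multiplier of $C^*(G)$. A Borel set $\mathcal O\subset\mathcal X$ defines an invariant projection $E_{\mathcal O}$ in every unitary representation.

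Let $\mathcal E\subset\mathcal X$ be the closure of the set of infinitesimal characters of the representations $\operatorname{Ind}_Q^G\sigma$, where $Q$ is parabolic and $\sigma$ is an irreducible unitary representation of $Q/U_Q$. The next argument is that of Borel and Casselman [BC].

**Lemma 2.3.** *The infinitesimal character of a square integrable representation is not in $\mathcal E$.*

*Proof.* There are finitely many conjugacy classes of $Q$, so we may fix one. Let $\mathfrak h$ be a $\theta$-stable Cartan subalgebra of the centralizer $\mathfrak l$ of $H_Q$. Since $\sigma$ is unitary, its parameter $\Lambda\in\mathfrak h_{\mathbb C}^*$ satisfies $-\bar\Lambda=w\Lambda$ for some $w$ in the Weyl group of $\mathfrak l_{\mathbb C}$. This condition is closed.

Suppose that such a $\Lambda$ belongs to a square integrable representation. Then $\Lambda$ is regular and lies in the real span of the roots, so $-\bar\Lambda=\theta\Lambda$. Moreover $G$ and $K$ have equal rank, so $\theta|_{\mathfrak h}$ lies in the Weyl group of $\mathfrak g_{\mathbb C}$. Regularity gives $\theta|_{\mathfrak h}=w$. This is impossible, because $wH_Q=H_Q$ and $\theta H_Q=-H_Q$. ∎

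## 3. Theorem A: The limit formula

### 3.1. Decay in the cusps

We show that the parts of the spectrum we need carry the weight that appears in Theorem B.

**Proposition 3.1.** *Let $E$ be one of the following projections on $L^2(G/\Gamma)$:*

- (a) *the projection onto the cusp forms;*
- (b) *the projection onto the sum of the subrepresentations isomorphic to a fixed $\pi\in\widehat G$;*
- (c) *$E_{\mathcal O}$, for a fixed compact set $\mathcal O\subset\mathcal X$ disjoint from $\mathcal E$.*

*Let $f\in C_c^\infty(G)$, and in case (c) assume that $f$ is left $K$-finite. Then there are $C,\eta>0$ such that for all $\Gamma$ and $x$,*
$$\|Ef_x\|^2\le C\,N(x)\,\varepsilon(x)^\eta .$$

*Proof.* By (2.2) we may assume that $\varepsilon=\varepsilon(x)$ is small. Choose $Q$ with $\varepsilon_Q(x)=\varepsilon$. Write $\mathfrak n,U,\kappa$ for $\mathfrak n_Q,U_Q,\kappa_Q$, and put
$$a_t=\exp(tH_Q),\qquad\Delta=\Gamma_x\cap Q,\qquad\Delta_U=\Gamma_x\cap U.$$

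*Step 1: averaging over $U$.* By Lemma 2.2(2), $\Sigma_x$ contains a lattice of $\mathfrak n$ with covering radius at most $DM\varepsilon$. The Baker–Campbell–Hausdorff formula gives
$$\exp(\mathfrak n\cap B_1)\subset\Omega\Delta_U,\qquad\Omega=\exp(\mathfrak n\cap B_{C\varepsilon}).$$
For small $\varepsilon$, the set $\Omega\Delta_U$ is therefore invariant under left multiplication by a neighbourhood of $e$ in $U$. Hence $U=\Omega\Delta_U=\Delta_U\Omega$.

Choose a fundamental domain $\mathcal F\subset\Omega$ for $\Delta_U\backslash U$, and let $f'(g)$ be the mean of $f(gu)$ over $u\in\mathcal F$. Both $f$ and $f'$ are supported in a fixed compact set $S$, and $\|f-f'\|_2\le C\varepsilon$. By (2.2),
$$\|f_x-f'_x\|\le C\varepsilon N(x)^{1/2},\qquad\|f'_x\|\le CN(x)^{1/2}.$$
It now suffices to prove
$$\|Ef'_x\|\le C\varepsilon^{\eta}\|f'_x\|\quad\text{for some }\eta>0.\tag{3.1}$$
By (2.1), $\langle\phi,f'_x\rangle$ is the mean of $R(f^*)\phi$ over the compact orbit $Ux$. It vanishes for cusp forms, which proves case (a).

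*Step 2: a model for the cusp.* Consider the covering $p:G/\Delta\to G/\Gamma$, $g\mapsto gx$, and the set
$$\mathcal G=\{g\in G:\varepsilon_{gQg^{-1}}(gx)\le\rho\}.$$
We claim that $p$ is injective on $\mathcal G/\Delta$. Suppose $g,g\gamma\in\mathcal G$ with $\gamma\in\Gamma_x$. By Lemma 2.2(1), the nilradicals of $Q_1=gQg^{-1}$ and $Q_2=g\gamma Q\gamma^{-1}g^{-1}$ lie in one unipotent subalgebra. So they lie in the nilradical of one parabolic subgroup $Q_0$. Taking orthogonal complements for the Killing form shows that the Lie algebras of $Q_1$ and $Q_2$ both contain that of $Q_0$. Conjugate parabolic subgroups with this property are equal, so $\gamma\in Q$.

Consequently the push-forward $p_*$ is isometric on functions supported in $\mathcal G/\Delta$.

Let $\mathcal H\subset L^2(G/\Delta)$ be the space of right $U$-invariant functions. As a representation of $G$, it is induced from a unitary representation of $Q/U$. The function
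$$\psi(g)=\sum_{\gamma\in\Delta}f'(g\gamma)$$
belongs to $\mathcal H$ and is supported in $S\Delta\subset\mathcal G$. Thus $p_*\psi=f'_x$ and $\|\psi\|=\|f'_x\|$.

*Step 3: case (b).* Define $T_t\psi(g)=e^{\kappa t/2}\psi(ga_t)$. Since $a_t$ is central modulo $U$ in $Q$, we have $\psi(ga_t)=\psi(\Phi_Q^tg)$. So $T_t$ is unitary on $\mathcal H$ by Lemma 2.1.

The support of $T_t\psi$ lies in $Sa_{-t}U\Delta=Sa_{-t}\Omega\Delta$. For $g$ in this set,
$$\varepsilon_{gQg^{-1}}(gx)\le C\varepsilon\max(e^{-t},e^{-Dt}).$$
Hence the support lies in $\mathcal G$ for $t\ge-t_0$, where $t_0=D^{-1}\log(1/\varepsilon)-C$. Its image in $G/\Gamma$ leaves every compact set as $t\to+\infty$.

Let $\phi$ be a smooth unit vector in the range of $E$, and let $\phi_Q(g)$ be the mean of $\phi(gux)$ over $u\in U/\Delta_U$. Put
$$u(t)=\langle\phi,p_*T_t\psi\rangle=e^{-\kappa t/2}\int_{G/\Delta}\phi_Q(ga_{-t})\overline{\psi(g)}\,dg.$$
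Then $|u(t)|\le\|\psi\|$ for $t\ge-t_0$, and $u(t)\to0$ as $t\to+\infty$.

The function $\phi_Q$ is right $U$-invariant and is an eigenfunction of $Z(\mathfrak g)$. The element $H_Q$ is integral over the image of $Z(\mathfrak g)$ under the Harish-Chandra homomorphism to the Levi subalgebra [HC]. Therefore $q(d/dt)u=0$ for a nonzero polynomial $q$ that depends only on $\pi$ and the conjugacy class of $Q$.

As $u$ tends to zero, it involves only roots of $q$ with negative real part. Such solutions form a finite-dimensional translation invariant space, on which
$$|u(0)|\le Ce^{-ct_0}\sup_{t\ge-t_0}|u(t)|$$
with $c>0$ depending only on $q$. Since $u(0)=\langle\phi,f'_x\rangle$, this proves (3.1).

*Step 4: case (c).* Let $\alpha\in C(K)$ be the idempotent of a finite set of $K$-types with $\alpha*f=f$. Then also $\alpha*f'=f'$. Put $\mathcal V=ER(\alpha)L^2(G/\Gamma)$.

The Casimir operators of $G$ and $K$ are bounded on $\mathcal V$, uniformly in $\Gamma$. Hence $\|R(y)\xi\|\le C|y|\,\|\xi\|$ for $y\in\mathfrak g$ and $\xi\in\mathcal V$. So a fixed member $b\in C_c(G)$ of an approximate identity satisfies $\|R(b)\xi-\xi\|\le\frac1{10}\|\xi\|$ on $\mathcal V$.

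Choose $z\in C_b(\mathc X)$ equal to $1$ on $\mathcal O$ and to $0$ on $\mathcal E$. Choose $h=\alpha*h\in C_c(G)$ within $\frac1{10}$ of $z\cdot(\alpha*b)$ in $C^*(G)$. Then $R(h)$ preserves $\mathcal V$ and satisfies $\|R(h)\xi\|\ge\frac45\|\xi\|$ there. On $\mathcal H$ the multiplier $z$ vanishes, so $h$ acts with norm at most $\frac1{10}$.

For $j\le c\log(1/\varepsilon)-C$, the function $h^{*j}\psi$ is supported in $\mathcal G/\Delta$. For these $j$,
$$\|Ef'_x\|\le(5/4)^j\|R(h)^jf'_x\|=(5/4)^j\|h^{*j}\psi\|\le8^{-j}\|f'_x\|.$$
The largest such $j$ gives (3.1). ∎

Combining Proposition 3.1 with Theorem B, we find in each of the three cases an $s>1$ with
$$\sup_\Gamma\int\|Ef_x\|^{2s}\,d\nu_\Gamma(x)<\infty.\tag{3.2}$$
So the functions $x\mapsto\|Ef_x\|^2$ are uniformly integrable.

### 3.2. Proof of Theorem A, assuming Theorem B

*Upper bounds.* We follow [DW1]. Let $E$ be as in case (b) and let $v$ be a smooth unit vector for $\pi$. For a nonzero $\chi\in C_c^\infty(G)$ with $0\le\chi\le1$, put
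$$f(g)=\chi(g)\overline{\langle\pi(g)v,v\rangle},\qquad I=\int\chi(g)\,|\langle\pi(g)v,v\rangle|^2dg.$$
Then $\|\pi(f)\|_{\rm HS}\ge I>0$ and $\|f\|_2^2\le I$. By (2.3),
$$\frac{m(\pi,\Gamma)}{\operatorname{vol}(G/\Gamma)}\,I^2\le\int\|Ef_x\|^2d\nu_\Gamma(x).$$
Together with (3.2), this proves part (1).

Now let $(\Gamma_n)$ converge to the trivial group. Outside a set whose probability tends to zero we have $\|Ef_x\|^2\le\|f\|_2^2\le I$. By uniform integrability,
$$\limsup_n\frac{m(\pi,\Gamma_n)}{\operatorname{vol}(G/\Gamma_n)}\le\frac1I .$$
As $\chi$ increases to $1$, the right side tends to $d(\pi)$. This proves (1.1) when $\pi$ is not square integrable.

*Square integrable $\pi$.* As in [RS, Sav], we combine the upper bound with an alternating sum. By [CD, La] there is a bi-$K$-finite $f_\pi\in C_c^\infty(G)$ with $\operatorname{tr}\pi(f_\pi)=1$ and with $\operatorname{tr}\sigma(f_\pi)=0$ in the following two cases:

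- $\sigma\not\cong\pi$ is tempered;
- $\sigma$ and $\pi$ have different infinitesimal characters.

By the Dixmier–Malliavin theorem [DM], $f_\pi$ is a finite sum $\sum_i u_i*v_i^*$ with $u_i,v_i\in C_c^\infty(G)$. Convolving with a $K$-idempotent, we may take $u_i$ and $v_i$ left $K$-finite.

By Lemma 2.3 there is a real function $z\in C_c(\mathcal X)$ that equals $1$ at the infinitesimal character of $\pi$ and whose support $\mathcal O$ misses $\mathcal E$. By (2.3) and (3.2), $R(f)E_{\mathcal O}$ is Hilbert–Schmidt for all left $K$-finite $f$. So the range of $E_{\mathcal O}$ decomposes discretely. Polarizing (2.3) gives
$$\sum_\sigma\frac{m(\sigma,\Gamma_n)}{\operatorname{vol}(G/\Gamma_n)}\operatorname{tr}\sigma(f_\pi)=\sum_i\int\langle R(z)(u_i)_x,(v_i)_x\rangle\,d\nu_{\Gamma_n}(x).\tag{3.3}$$
Here $\sigma$ runs over the finitely many representations with the same infinitesimal character as $\pi$.

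The integrands are uniformly integrable by (3.2). They converge in probability to $\langle\lambda(z)u_i,v_i\rangle$. To see this, fix $\beta>0$. Choose $b,h\in C_c(G)$ with $\|b*u_i-u_i\|_2\le\beta$ and $\|h-zb\|_{C^*(G)}\le\beta$. If $\Gamma_x$ meets a large enough compact set trivially, then
$$\langle R(z)(u_i)_x,(v_i)_x\rangle=\langle h*u_i,v_i\rangle+O(\beta)=\langle\lambda(z)u_i,v_i\rangle+O(\beta).$$

By the Plancherel formula, the right side of (3.3) therefore tends to
$$\int z(\sigma)\operatorname{tr}\sigma(f_\pi)\,d\mu_{\rm Pl}(\sigma)=d(\pi).$$
On the left, the tempered $\sigma\not\cong\pi$ contribute nothing. The non-tempered $\sigma$ contribute $o(1)$ by the upper bound. This proves (1.1). ∎

## 4. Theorem C: Principal congruence subgroups

Let $\mathbf G$ be as in Theorem C. Put $K_p=\mathbf G(\mathbb Q_p)\cap\mathrm{SL}_m(\mathbb Z_p)$ and $K_f=\prod_pK_p$, and let $K(n)\subset K_f$ be the principal congruence subgroup. Set
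$$G_n=K_f/K(n),\qquad\mathcal A=L^2(\mathbf G(\mathbb A)/\mathbf G(\mathbb Q)).$$
By strong approximation, $L^2(G/\Gamma(n))$ is the space of $K(n)$-fixed vectors in $\mathcal A$. Let $E^\perp$ be the projection onto the orthogonal complement of the cusp forms, and let $x_n$ be the base point of $G/\Gamma(n)$.

The main step is to show that a fixed bump function becomes cuspidal as the level grows.

**Proposition 4.1.** *For every $f\in C_c^\infty(G)$ we have $\|E^\perp f_{x_n}\|\to0$.*

### 4.1. A relation satisfied by Eisenstein series

Call a prime $\ell$ *good* if $\mathbf G$ splits over $\mathbb Q_\ell$ and $K_\ell$ is hyperspecial. There are infinitely many good primes.

For each standard proper parabolic $\mathbb Q$-subgroup $\mathbf P$, the set $\mathbf P(\mathbb A_f)\backslash\mathbf G(\mathbb A_f)/K_f$ is finite and has rational representatives. Conjugating by these representatives gives a finite set $\mathcal P$ of parabolic $\mathbb Q$-subgroups.

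For $\mathbf P=\mathbf M\mathbf U\in\mathcal P$, fix a nontrivial $\mathbb Q$-cocharacter $\mu=\mu_{\mathbf P}$ of the centre of $\mathbf M$. After replacing $\mu$ by a multiple, we have $\mu(\mathbb Z_p^\times)\subset K_p$ for all $p$. Let $P_n,U_n\subset G_n$ be the images of $\mathbf P(\mathbb A_f)\cap K_f$ and $\mathbf U(\mathbb A_f)\cap K_f$.

If $\ell\nmid n$, then $\mu(\ell)$ defines an element $t_n\in P_n$ that is central modulo $U_n$. For $\tau\in\widehat{G_n}$, let $S_{\mathbf P}(\tau)$ be the set of eigenvalues of $t_n$ on the invariants $\tau^{U_n}$.

**Lemma 4.2.** *Let $\Pi$ be an irreducible representation in the spectral decomposition of $E^\perp\mathcal A$ that contains the $K_f$-type $\tau\in\widehat{G_n}$. Then $\tau^{U_n}\ne0$ for some $\mathbf P\in\mathcal P$. If $\ell\nmid n$ is good, then moreover*
$$\ell^{\langle\Lambda,\mu_{\mathbf P}\rangle}\,\mu_{\mathbf P}(s)\in S_{\mathbf P}(\tau)^{-1}\tag{4.1}$$
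*for some representative $\Lambda$ of the infinitesimal character of $\Pi_\infty$ and some representative $s$ of the Satake parameter of $\Pi_\ell$.*

In (4.1), $\mu_{\mathbf P}$ is conjugated into a fixed maximal torus $\mathbf T$ and is also viewed as a character of the dual torus $\widehat T$.

*Proof.* By Langlands' spectral decomposition [MW], $\Pi$ is a subquotient of a representation induced from a cuspidal automorphic representation $\sigma$ of a proper Levi subgroup. The representation $\sigma$ need not be unitary.

By Mackey's formula and Frobenius reciprocity, we may take the parabolic to be some $\mathbf P\in\mathcal P$ for which there is a nonzero $(\mathbf P(\mathbb A_f)\cap K_f)$-map $\tau\to\sigma_f$. Hence $\tau^{U_n}\neq0$.

The central character of $\sigma$ is trivial on the rational point $\mu(\ell)$. Its value at $\infty$ is $\ell^{\langle\Lambda,\mu\rangle}$. Its value at $\ell$ is $\mu(s)$, by uniqueness of cuspidal support. The product of its values at the remaining places lies in $S_{\mathbf P}(\tau)$, because of the map $\tau\to\sigma_f$. This gives (4.1). ∎

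### 4.2. Typical representations of $G_n$

Equip $\widehat{G_n}$ with the probability measure $\mathsf p(\tau)=(\dim\tau)^2/|G_n|$. Let $\omega(n)$ be the number of primes dividing $n$. For a prime $\ell$, let $\Gamma^\ell$ be the group of rational points that lie in $K_p$ for all $p\ne\ell$.

**Lemma 4.3.** *There are $C>0$ and $c\in(0,1)$ such that the following hold for all $\mathbf P\in\mathcal P$.*

1. *$\mathsf p\{\tau:\tau^{U_n}\ne0\}\le C(1-c)^{\omega(n)}$.*
2. *If $\ell\nmid n$, then $\sum_\tau\mathsf p(\tau)\,\#S_{\mathbf P}(\tau)\le C^{\omega(n)}$.*
3. *If $\gamma\in\Gamma^\ell$ is not central, then $\sum_\tau\mathsf p(\tau)|\chi_\tau(\gamma)/\dim\tau|^2\to0$ as $n\to\infty$ through integers prime to $\ell$.*

*Proof.* (1) The measure $\mathsf p$ is a product over the prime powers $p^j$ that divide $n$ exactly. So it suffices to show that $\tau^{U_{p^j}}=0$ with probability at least $c$, for all large $p$ and all $j\geq1$.

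For large $p$, the group $\mathbf G$ has a semisimple model over $\mathbb Z_p$. Its special fibre contains an anisotropic maximal torus $T$, which lies in no proper parabolic $\mathbb F_p$-subgroup. Let $r$ be the absolute rank and $W$ the absolute Weyl group.

Suppose $j=1$. All but $O(p^{r-1})$ characters of $T(\mathbb F_p)$ are in general position. By [DL, §§6–8], each of these gives an irreducible cuspidal representation of dimension $|G_p|_{p'}/|T(\mathbb F_p)|$, and at most $|W|$ characters give the same representation. Each such representation has mass $p^{-r}(1+O(1/p))$. Their total mass is at least $|W|^{-1}-O(1/p)$.

Suppose $j\ge2$. The kernel of $G_{p^j}\to G_{p^{j-1}}$ is $\mathfrak g(\mathbb F_p)$, which we identify with its dual by the Killing form. Each $\tau$ lies over one adjoint orbit $O$, and the representations over $O$ have total mass $|O|/|\mathfrak g(\mathbb F_p)|$. If $\tau^{U_{p^j}}\ne0$, then $O$ meets $(\operatorname{Lie}\mathbf U)^\perp=\operatorname{Lie}\mathbf P$. Orbits of regular elements of $\operatorname{Lie}T$ do not meet it. They make up a proportion at least $|W|^{-1}-O(1/p)$ of $\mathfrak g(\mathbb F_p)$.

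(2) Each eigenspace of $t_n$ in $\tau^{U_n}$ is a $P_n$-module. By Frobenius reciprocity its dimension is at least $\dim\tau/[G_n:P_n]$. Therefore
$$\sum_\tau\mathsf p(\tau)\,\#S_{\mathbf P}(\tau)\le[G_n:P_n]\sum_\tau\frac{\dim\tau\,\dim\tau^{U_n}}{|G_n|}=\frac{[G_n:P_n]}{|U_n|}.$$
Both $[G_{p^j}:P_{p^j}]$ and $|U_{p^j}|$ are comparable to $p^{j\dim\mathbf U}$, uniformly in $p$ and $j$. For large $p$ this follows from smoothness. For each remaining $p$ it holds because the groups are $p$-adic analytic.

(3) By column orthogonality, the sum is the reciprocal of the size of the conjugacy class of $\gamma$ in $G_n$. The $\Gamma(1)$-conjugacy class of $\gamma$ is infinite by Borel density. Any finite subset of it injects into $G_n$ for large $n$. ∎

### 4.3. Proof of Proposition 4.1

Write $f_{x_n}=\sum_\tau\xi_{n,\tau}$ for the decomposition into $K_f$-types. Let $\ell\nmid n$ be good and put $F=f\otimes1_{K_\ell}$. For $h\in C_c(G\times\mathbf G(\mathbb Q_\ell))$, unfolding gives
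$$\langle R(h)\xi_{n,\tau},\xi_{n,\tau}\rangle=\mathsf p(\tau)\sum_{\gamma\in\Gamma^\ell}\frac{\overline{\chi_\tau(\gamma)}}{\dim\tau}\,\langle(h*F)(\cdot\,\gamma),F\rangle.\tag{4.2}$$
Since $\Gamma^\ell$ is discrete in $G\times\mathbf G(\mathbb Q_\ell)$, the sum runs over a finite set that is independent of $n$ and $\tau$.

The same computation with $\Gamma(1)$ in place of $\Gamma^\ell$ gives
$$\|\xi_{n,\tau}\|^2\le C_S\,\|f\|_2^2\,\mathsf p(\tau)\tag{4.3}$$
for $f$ supported in a compact set $S$.

Suppose that $\|E^\perp f_{x_n}\|^2\ge2\beta>0$ along a subsequence. By (4.3), the set
$$\mathcal T_n=\{\tau:\|E^\perp\xi_{n,\tau}\|^2\ge\beta\,\mathsf p(\tau)\}$$
has measure bounded away from zero. By Lemmas 4.2 and 4.3(1), $\omega(n)$ is then bounded. After passing to a further subsequence, a fixed good prime $\ell$ divides no $n$.

By Lemma 4.3(2), Lemma 4.3(3) and Markov's inequality, we can choose $\tau_n\in\mathcal T_n$ such that:

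- the sets $S_{\mathbf P}(\tau_n)$ have bounded cardinality;
- $\chi_{\tau_n}(\gamma)/\dim\tau_n\to0$ for every non-central $\gamma\in\Gamma^\ell$.

Passing to a subsequence once more, each $S_{\mathbf P}(\tau_n)$ converges to a finite, possibly empty, subset $S_{\mathbf P}$ of the unit circle. We may also assume that the central character of $\tau_n$ is constant on the centre of $\Gamma^\ell$.

Let $\mathsf m_n$ be the spectral measure of $\mathsf p(\tau_n)^{-1/2}\xi_{n,\tau_n}$ on $\mathcal X\times\widehat T/W$, the space of infinitesimal characters and Satake parameters. In the limit only central elements survive in (4.2). So (4.2), divided by $\mathsf p(\tau_n)$, converges to a matrix coefficient
$$\langle h*(f''\otimes1_{K_\ell}),\,f\otimes1_{K_\ell}\rangle$$
of the regular representation, where $f''$ is a linear combination of central translates of $f$.

By (4.3), this convergence extends to all $h$ in the group $C^*$-algebra. It extends to bounded continuous functions on $\mathcal X\times\widehat T/W$ by the approximation used after (3.3). Hence $\mathsf m_n$ converges weakly to a measure $\mathsf m$, which is the product of a finite measure on $\mathcal X$ and the spherical Plancherel measure at $\ell$. The latter is absolutely continuous with respect to Haar measure on the compact torus in $\widehat T$ [Mac].

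Let $Y_n$ be the set of parameters that satisfy (4.1) with $\tau=\tau_n$ for some $\mathbf P$. Define $Y$ in the same way from the sets $S_{\mathbf P}$. For a fixed infinitesimal character, the slice of $Y$ is a finite union of cosets of kernels of nontrivial characters of $\widehat T$. Therefore $\mathsf m(Y)=0$.

Let $Y^\delta$ be the closed set obtained by replacing each $S_{\mathbf P}^{-1}$ with its closed $\delta$-neighbourhood. It contains $Y_n$ for large $n$, and it decreases to $Y$ as $\delta\to0$. Weak convergence now gives $\mathsf m_n(Y_n)\to0$. But Lemma 4.2 and $\tau_n\in\mathcal T_n$ give $\mathsf m_n(Y_n)\ge\beta$, a contradiction. ∎

### 4.4. Proof of Theorem C, assuming Theorem B

Let $E=1-E^\perp$. Since $\Gamma(n)$ is normal in $\Gamma(1)$, the quantity $\|Ef_x\|^2$ depends only on the image of $x$ in $G/\Gamma(1)$.

For fixed $g\in G$ we have $f_{gx_n}=(f(\cdot\,g^{-1}))_{x_n}$. The norm of this vector equals $\|f\|_2$ for large $n$. By Proposition 4.1, $\|Ef_x\|^2\to\|f\|_2^2$ pointwise on $G/\Gamma(1)$.

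By (3.2) the convergence also holds in mean, so (2.3) gives
$$\frac{\|R_{\rm cusp}(f)\|_{\rm HS}^2}{\operatorname{vol}(G/\Gamma(n))}\to\|f\|_2^2.$$
Polarization proves the theorem for functions $u*v^*$. These span $C_c^\infty(G)$ by [DM]. ∎

## 5. Theorem B: Uniform integrability

Since $\varepsilon\le1$, we may assume $\eta\le1/(D+1)$. Put $s=1+\eta/(2D^2)$. Then for every parabolic subgroup $Q$,
$$s(\kappa_Q-\eta)-\kappa_Q\le-\eta/2.\tag{5.1}$$

### 5.1. A height function

For $r\le\rho$, let $V_x(r)$ be the linear span of $\Sigma_x\cap B_r$. For $1\le i\le D$, let $\delta_i(x)$ be the least $r\le\rho$ with $\dim V_x(r)\ge i$, and put $\delta_i(x)=\rho$ if there is none. By Lemma 2.2(1), $\delta_D=\rho$.

We first compare $N$ with these minima. Apply Lemma 2.2(2) to the algebra generated by $\Sigma_x\cap B_\rho$. The successive minima of the resulting lattice $L$ are at least $\delta_i(x)/M$, and $\Sigma_x\cap B_\rho\subset L$. The standard bound for lattice points in a ball gives
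$$N(x)\le C\prod_{i=1}^D\delta_i(x)^{-1}.\tag{5.2}$$

Let $t\ge1$ be a parameter, to be fixed at the end. Put $A=e^{Dt}$ and $r_k=\rho A^{-3(D+1-k)}$ for $1\le k\le D$. Define
$$F(x)=\max_{0\le k\le D}\ \prod_{i=1}^k\frac{r_i}{\delta_i(x)}\ \geq 1,\qquad\Psi(x)=F(x)\,\varepsilon(x)^\eta.$$
By (5.2), $N\le C_tF$. So it suffices to bound the integral of $\Psi^s$.

### 5.2. Dilating the short vectors

Suppose $F(x)>1$, and let $k=k(x)\ge1$ be the least index attaining the maximum. Maximality gives $\delta_k(x)\le r_k$, hence $k<D$. It also gives $\delta_{k+1}(x)\ge r_{k+1}=A^3r_k$. So $V=V_x(r_k)$ has dimension $k$, and
$$V_x(r)=V\qquad\text{for }r_k\le r<A^3r_k.\tag{5.3}$$

Let $Q=Q(x)$ be the Borel–Tits parabolic of the algebra generated by $V$. It is rational at $x$, and $V\subset\mathfrak n_Q$. Define
$$a=\exp(tH_Q),\qquad x'=ax.$$
Since $\|\operatorname{Ad}_a^{\pm1}\|\le A$, it follows from (5.3) that
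$$V_{x'}(Ar_k)=\operatorname{Ad}_aV.\tag{5.4}$$

**Lemma 5.1.** *Let $Z\subset\{F>1\}$ be a Borel set on which $k(x)$ and the conjugacy class of $Q(x)$ are constant. Then $x\mapsto x'$ is injective on $Z$ and multiplies $\nu_\Gamma$ by $e^{\kappa_Qt}$.*

*Proof.* By (5.4), the point $x'$ and the number $k$ determine $\operatorname{Ad}_aV$. They therefore determine its parabolic $aQa^{-1}=Q$, hence also $a$ and $x$.

If $x=g\Gamma$, then $Q(x)=gPg^{-1}$ for one of the countably many parabolic subgroups $P$ that are rational for $\mathfrak g_{\mathbb Q}$. So $Z$ splits into countably many Borel pieces, on each of which the map lifts to some $\Phi_P^t$. Now apply Lemma 2.1. ∎

**Lemma 5.2.** *There is $C_1\ge1$, independent of $t$, such that*
$$\Psi(x)\le C_1\,e^{(\kappa_Q-\eta)t}\,\Psi(x')\qquad\text{whenever }F(x)>1.$$

*Proof.* Let $J$ be the Jacobian of $\operatorname{Ad}_a$ on $V$. Let $L$ be the lattice that Lemma 2.2(2) attaches to the algebra generated by $V$.

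The lattice $L\cap V$ contains independent vectors of lengths $\delta_1(x),\dots,\delta_k(x)$. So $\operatorname{Ad}_aM(L\cap V)$ is a rank $k$ lattice inside $\Sigma_{x'}$, of covolume at most $M^kJ\prod_{i\le k}\delta_i(x)$. Minkowski's second theorem gives
$$\prod_{i\le k}\delta_i(x')\le C_1J\prod_{i\le k}\delta_i(x),\qquad\text{and hence}\qquad F(x)\le C_1J\,F(x').$$

*Case 1: $V\ne\mathfrak n_Q$.* The eigenvalues of $\operatorname{ad}H_Q$ on $\mathfrak n_Q$ are at least $1$ and sum to $\kappa_Q$. Since $V$ is a proper subspace, $J\le e^{(\kappa_Q-1)t}$. We always have $\varepsilon(x)\le A\varepsilon(x')$. Thus
$$\Psi(x)\le C_1e^{(\kappa_Q-1+D\eta)t}\Psi(x'),$$
and $-1+D\eta\le-\eta$.

*Case 2: $V=\mathfrak n_Q$.* Now $J=e^{\kappa_Qt}$ and $\varepsilon(x)\le r_k$. It suffices to show that $\varepsilon(x)\le e^{-t}\varepsilon(x')$. This is clear if $\varepsilon(x')\ge Ar_k$.

Otherwise some nilradical is spanned by vectors of $\Sigma_{x'}$ of norm at most $\varepsilon(x')<Ar_k$. By (5.4), these vectors lie in $\operatorname{Ad}_aV=\mathfrak n_Q$, where $\operatorname{Ad}_a^{-1}$ contracts by a factor at least $e^{t}$. Their images lie in $\Sigma_x$, span a nilradical, and have norm at most $e^{-t}\varepsilon(x')$. ∎

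### 5.3. Proof of Theorem B

For $T>0$, put $\Psi_T=\min(\Psi,T)$. Since $C_1e^{(\kappa_Q-\eta)t}\ge1$, Lemma 5.2 holds for $\Psi_T$ as well.

Split $\{F>1\}$ into at most $D2^D$ sets $Z$ as in Lemma 5.1. By Lemmas 5.1 and 5.2 and by (5.1), each of them satisfies
$$\int_Z\Psi_T^s\,d\nu_\Gamma\le C_1^s\,e^{s(\kappa_Q-\eta)t-\kappa_Qt}\int_{G/\Gamma}\Psi_T^s\,d\nu_\Gamma\le C_1^2\,e^{-\eta t/2}\int_{G/\Gamma}\Psi_T^s\,d\nu_\Gamma.$$
Fix $t$ so large that $D2^DC_1^2e^{-\eta t/2}\le\frac12$. On $\{F=1\}$ we have $\Psi\le1$. Therefore
$$\int\Psi_T^s\,d\nu_\Gamma\le1+\tfrac12\int\Psi_T^s\,d\nu_\Gamma.$$
The integrals are finite, so they are at most $2$. Letting $T\to\infty$ gives $\int\Psi^s\,d\nu_\Gamma\le2$. As $t$ depends only on $G$ and $\eta$, this proves Theorem B and completes the proofs of Theorems A and C. ∎

**Remark 5.3.** The weight cannot be removed. In the cusp of $\mathrm{SL}_2(\mathbb Z)$ at height $y$ we have $N\asymp y$ and $\varepsilon\asymp y^{-1}$, and the measure is $y^{-2}dy$. So $N$ is not integrable, and for $0<\eta<1$ the function $N\varepsilon^\eta$ lies in $L^s$ exactly when $s<1/(1-\eta)$.
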